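\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbf{E}}
\newcommand{\pE}{\widetilde{\mathbf{E}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\SA}{\mathrm{SA}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Sherali--Adams Takes a Square Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a $99\%$-satisfiable $2$-CSP over an alphabet of size $q$, it is NP-hard to satisfy a $q^{-1+\epsilon}$ fraction of the constraints. We show that the Sherali--Adams linear programming hierarchy satisfies an $\Omega(1/\sqrt q)$ fraction using $n^{1-\Omega(1/\log q)}$ rounds, on every $n$-variable instance. This is tight up to an absolute constant: there are instances of value $O(1/\sqrt q)$ that sum-of-squares of degree $\Omega(n)$ cannot refute. So the soundness threshold for $2$-CSPs moves from $q^{-1+o(1)}$ in polynomial time to $\Theta(1/\sqrt q)$ for subexponential hierarchies, and linear programs already attain it.

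For instances of arbitrary value, the same LP has approximation ratio $\Omega(q^{-2/3})$. Our results also imply that two-query PCPs of almost-linear size must have soundness error $\Omega(1/\sqrt q)$, unless \textsc{3-sat} can be solved in time $\exp(n^{1-\Omega(1)})$.
\end{abstract}

\section{Introduction}

A \emph{$2$-CSP} is a weighted list of constraints, each involving two variables that range over an alphabet $[q]$. The task is to satisfy as much weight as possible, and we write $\OPT$ for the best achievable fraction. \textsc{Max-cut} is an example with $q=2$. For large $q$ the problem includes Unique Games, Label Cover, and the value of any two-prover game.

Suppose we are promised that an instance is almost satisfiable. What fraction of its constraints can we satisfy, as a function of $q$? Two lines of work bear on this question.

\paragraph{Polynomial time.}
Here the answer is essentially $1/q$. Kindler, Kolla and Trevisan~\cite{KKT16} obtain approximation ratio $\Omega((\log q)/q)$ by semidefinite programming (SDP). On the hardness side, Chan~\cite{Cha16} proved soundness $O((\log q)/\sqrt q)$. His exponent $1/2$ stood for a decade, until Minzer and Zheng~\cite{MZ24} showed that for every $\epsilon>0$ and all large $q$, it is NP-hard to distinguish $\OPT\ge 1-\epsilon$ from $\OPT\le q^{-1+\epsilon}$.

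\paragraph{Subexponential relaxations.}
The $R$-round Sherali--Adams linear program (LP) has size $(nq)^{O(R)}$. For \textsc{max-cut} it stays within $\epsilon$ of the trivial ratio even after $n^{\gamma(\epsilon)}$ rounds~\cite{CMM09}, and for a long time it was considered much weaker than SDPs. O'Donnell and Schramm~\cite{OS19} then found that $n^\alpha$ rounds can certify spectral bounds on random graphs. Hopkins, Schramm and Trevisan~\cite{HST20} carried this to the worst case, obtaining nontrivial guarantees for \textsc{max-cut} and Unique Games. They left open what subexponential LPs can do for general $2$-CSPs.

\paragraph{How far can an LP go?}
These results show LPs catching up with guarantees that spectral methods had already achieved. They do not tell us where the power of subexponential LPs ends, or whether subexponential SDPs go further. We answer both questions, up to a constant factor, for almost satisfiable $2$-CSPs.

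\subsection{Our results}

In this introduction $q$ is fixed and $n$ grows. The formal statements hold for all $n$ and $q$, with an extra factor $\mathrm{poly}(q,\log n)$ in the number of rounds.

\begin{theorem}[Simplified version of Theorem~\ref{thm:main}]\label{thm:intro}
Let $\delta=1/(4\log_2 q)$. If the $\widetilde O(n^{1-\delta})$-round Sherali--Adams relaxation of a $2$-CSP has value $c$, then
\[
\OPT\ \ge\ \Omega(c^3/\sqrt q).
\]
An assignment of this value can be found in randomized time $\exp(\widetilde O(n^{1-\delta}))$.
\end{theorem}

The theorem makes no assumption on the constraints or on the constraint graph. Its guarantee cannot be improved, even with many more rounds of the stronger sum-of-squares (SOS) hierarchy.

\begin{theorem}[Simplified version of Theorem~\ref{thm:lb}]\label{thm:introlb}
For every $q$ and infinitely many $n$, there is a $2$-CSP with $\OPT\le O(1/\sqrt q)$ whose degree-$\Omega_q(n)$ SOS relaxation has value $1$.
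\end{theorem}

Thus the problem of distinguishing $\OPT\ge .99$ from $\OPT\le s$ changes character at $s=\Theta(1/\sqrt q)$. Above this point, SOS needs linear degree. Below it, an LP of size $\exp(n^{1-\Omega(1)})$ solves the problem, although it remains NP-hard down to $s=q^{-1+\epsilon}$.

The same argument settles \emph{$d$-to-$d$ games}, in which each label is compatible with at most $d$ labels at the other end of a constraint. There the threshold is $\Theta(1/d)$, with no dependence on the alphabet size once $q\ge d^2$ (Corollary~\ref{cor:dtod} and Theorem~\ref{thm:lb}).

\subsubsection{A limit on short PCPs}

Theorem~\ref{thm:intro} is one end of a tradeoff. For $1/2<\alpha<1$, the guarantee of $\widetilde O(n^\alpha)$ rounds is $\Omega(c^3q^{-\alpha/(3\alpha-1)})$. Taking $\alpha$ slightly below $1/\kappa$ gives the following.

\begin{corollary}
Let $1\le\kappa<2$. Suppose a polynomial-time reduction maps $N$-variable \textsc{3-sat} to $2$-CSPs over $[q]$ with $N^{\kappa+o(1)}$ variables, completeness at least $1/2$ and soundness $s$. Then $s\ge\Omega(q^{-1/(3-\kappa)})$, unless \textsc{3-sat} can be solved in time $\exp(N^{1-\Omega(1)})$.\footnote{This hypothesis is weaker than the Exponential Time Hypothesis. It is consistent with the recent $2^{O(N/\sqrt{\log N})}$-time algorithms for sparse instances; see \cite[Theorem~2.2]{KKN26}.}
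\end{corollary}

Under this hypothesis, any improvement on Chan's exponent $1/2$ requires a polynomial blowup in size.

\subsubsection{Any value, and any polynomial number of rounds}

Theorem~\ref{thm:intro} is weak when $c$ is tiny. A different rounding scheme covers that case.

\begin{theorem}[Simplified version of Theorems~\ref{thm:ratio} and~\ref{thm:alla}]\label{thm:introratio}
The relaxation in Theorem~\ref{thm:intro} has approximation ratio $\Omega(q^{-2/3})$ on all $2$-CSPs. Also, for every $\alpha>0$ there is $\gamma>0$ such that $\widetilde O(n^\alpha)$-round value $c$ implies $\OPT\ge\Omega_\alpha(c^3q^{-1+\gamma})$.
\end{theorem}

For large $q$, both guarantees are NP-hard to match~\cite{MZ24}. We do not know whether the exponent $2/3$ can be lowered to $1/2$. Our bounds are asymptotic in $q$, and they give nothing new for \textsc{max-cut}.

\subsection{Prior work}

Arora, Barak and Steurer~\cite{ABS15} gave a subexponential algorithm for Unique Games. The closest work to ours is Steurer's extension to $d$-to-$1$ games~\cite{Ste10}. On satisfiable instances over a fixed alphabet, his algorithm satisfies a $d^{-O(1/\alpha^2)}$ fraction of the constraints in time $\exp(O(n^\alpha))$. For regular projection constraints, one can combine this with a random assignment to get some exponent below $1$, as in the second part of Theorem~\ref{thm:introratio}. Our contribution is the sharp exponent, for arbitrary constraints, by an LP. To our knowledge it was not previously known for any subexponential algorithm.

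We build on three ideas. Conditioning to reduce global correlation is from~\cite{BRS11,RT12}. Using spiders to pass from edges to long walks within Sherali--Adams is from~\cite{OS19}. That idea was developed further in~\cite{HST20}, and Kothari and Lin~\cite{KL26} use an approximate Cauchy--Schwarz inequality in Sherali--Adams to refute semirandom CSPs. Controlling a walk on a small-set expander by comparing its $\ell_1$ and $\ell_2$ norms is from~\cite{ABS15,Ste10}. The new ingredient is Theorem~\ref{thm:cs}, which combines these ideas for matrix-valued walks and loses nothing in the dimension of the matrices.

Our lower bound starts from the SOS hardness of pairwise uniform predicates~\cite{Tul09,KMOW17}. Codes of dimension two were used for related purposes in~\cite{BCG12,Cha16}. The usual constraint-versus-variable game loses a nearly logarithmic factor in soundness. We avoid this loss by passing to the collision form of the game, in the sense of~\cite{DS14}.

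\subsection{Techniques}

Suppose that the LP has value $1$ with uniform marginals, and that each constraint allows exactly $d$ partners per label. A random assignment satisfies a $d/q$ fraction of the constraints. We aim to find disjoint small sets of variables that together contain an $\Omega(1/d)$ fraction of the constraints. Sherali--Adams supplies a true solution on each small set, so all of those constraints can be satisfied. The better of $d/q$ and $1/d$ is at least $1/\sqrt q$.

A star shows where $1/d$ comes from. Let $\xi_v\in\R^q$ be the centered indicator vector of the label of $v$, and let $B_{uv}$ be the $0/1$ matrix of a constraint. We may regard $B_{uv}\xi_v$ as the vote that $v$ casts for the label of $u$. For $d\ll q$, this vote has squared length about $d$, and its inner product with $\xi_u$ is about $1$. If $u$ has $k$ pairwise uncorrelated neighbors, Cauchy--Schwarz gives
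\[
k\ \approx\ \pE\Big\langle \xi_u,\sum_v B_{uv}\xi_v\Big\rangle\ \lesssim\ \sqrt{kd},
\qquad\text{so}\qquad k\lesssim d.
\]
The same calculation underlies the Kesten--Stigum bound for trees~\cite{KS66}.

Conditioning makes \emph{random} pairs of variables uncorrelated. It does not do so for the neighbors of a vertex. We therefore stretch the star into a spider with legs of length $\Theta(\log n)$, and carry the votes along the legs. Suppose small sets keep at most an $r$ fraction of their edges. We show that the graph then behaves as though each vertex had about $1/r$ uncorrelated neighbors, which forces $r\gtrsim 1/d$.

It matters that the votes are vectors. A single pair of compatible labels has correlation only $1/d$, so arguing one pair at a time gives $r\gtrsim 1/d^2$ and the exponent $2/3$. The difficulty with vectors is that $B_{uv}$ stretches an honest vote by $\sqrt d$, but has operator norm $d$. Along a walk, the larger factor could be paid at every step. We prevent this by changing basis at each vertex, so that the incoming matrices become contractions in mean square.

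\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation, and Section~\ref{sec:main} proves the main theorem. Section~\ref{sec:lb} gives the matching lower bound. Section~\ref{sec:more} proves Theorem~\ref{thm:introratio}.

\section{Setup and preliminaries}\label{sec:prelim}

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm and $\log$ for $\log_2$. Implicit constants are absolute unless subscripted.

\subsection{2-CSPs and their relaxations}

\begin{definition}
A \emph{$2$-CSP} has a set $V$ of $n\ge2$ variables with values in $[q]$, where $q\ge 2$. Each constraint $e$ consists of distinct variables $u,v$, a nonempty set $P_e\subseteq[q]^2$ of allowed pairs, and a weight $\omega_e\ge0$. The weights sum to $1$. Parallel constraints are allowed.
\end{definition}

A uniformly random assignment shows that $\OPT\ge q^{-2}$.

\begin{definition}
An \emph{$R$-local pseudodistribution} $\mu$ consists of a distribution $\mu_S$ of $(X_u)_{u\in S}$ for each $S\subseteq V$ with $|S|\le R$. These distributions must agree on common variables. We write $\pE$ for the expectation of a function of at most $R$ variables, and extend it linearly to sums of such functions. The \emph{value} of $\mu$ is $\sum_e\omega_e\,\mu_{uv}(P_e)$. The \emph{$R$-round Sherali--Adams value} $\SA_R$ is the largest value of an $R$-local pseudodistribution.
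\end{definition}

We have $\SA_R\ge\OPT$, with equality if $R\ge n$. Conditioning an $R$-local pseudodistribution on the values of $j$ variables gives an $(R-j)$-local one. The \emph{degree-$R$ SOS} relaxation optimizes over linear functionals $\pE$ on polynomials of degree at most $R$ in the indicators $\mathbf 1[X_u=x]$. It requires $\pE 1=1$ and $\pE g^2\ge0$ whenever $\deg g\le R/2$.

\subsection{Weighted graphs}

Our graphs have nonnegative edge weights $w_e$. They may have parallel edges but no loops. We regard an edge $e=\{u,v\}$ as two \emph{arcs} $u\to v$ and $v\to u$, each of weight $w_e/2$. The degree $\deg(u)$ is the total weight of arcs leaving $u$. We write $w(S)$ for the total weight of edges inside $S$.

\begin{definition}
A probability distribution $\pi>0$ on the vertices \emph{dominates} $G$ if $\deg(u)\le\pi(u)$ for all $u$. We then call $G$ \emph{$(\nu,r)$-sparse} if $w(S)\le r\,\pi(S)$ whenever $\pi(S)\le\nu$.

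If $G$ has $n$ vertices and total weight $1$, its \emph{standard measure} is $\pi(u)=\frac12\deg(u)+\frac1{2n}$.
\end{definition}

\subsection{Conditioning}

The \emph{global correlation} of $\mu$ with respect to $\pi$ is
\[
\GC_\pi(\mu)=\E_{u,v\sim\pi}\,\|\mu_{uv}-\mu_u\otimes\mu_v\|_1^2 .
\]
Here $u$ and $v$ are independent, and $\mu_{uu}$ is the law of $(X_u,X_u)$.

\begin{lemma}[cf.~\cite{BRS11,RT12}]\label{lem:pin}
Let $\mu$ be $(L+2)$-local with value $c>0$, and let $\pi$ be a distribution on $V$. Then some conditioning $\mu'$ of $\mu$ on at most $L$ variables has value at least $c/2$ and satisfies $\GC_\pi(\mu')\le 4(\ln q)/(cL)$.
\end{lemma}

\begin{proof}
Draw $u,v_1,\dots,v_L\sim\pi$ independently. The chain rule for mutual information gives
\[
\sum_{j=0}^{L-1} I(X_u;X_{v_{j+1}}\mid X_{v_1},\dots,X_{v_j})\le\ln q .
\]
Choose $j<L$ uniformly, and condition on a sample of $X_{v_1},\dots,X_{v_j}$. By Pinsker's inequality, the expected global correlation is at most $2(\ln q)/L$. The expected value is $c$, so the value is at least $c/2$ with probability at least $c/2$. Some outcome in this event has the required global correlation.
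\end{proof}

\section{2-CSP certifications from matrix-valued walks}\label{sec:main}

In this section we prove the main theorem. Throughout, fix exponents $0<b<\alpha<1$ and put
\[
\beta=\frac{\alpha-b}{1-b}\in(0,1).
\]
We will use about $n^\alpha$ rounds and look for sets of about $n^{1-b}$ variables. In the main application, $\alpha$ and $\beta$ are close to $1$ and $b$ is close to $0$.

\begin{definition}\label{def:system}
Let $\mu$ be a pseudodistribution on the vertices of $G$. A \emph{system} assigns to each vertex a vector $\xi_u=\xi_u(X_u)\in\R^D$ with $\pE\xi_u=0$. It assigns to each arc $f$ a matrix $B_f\in\R^{D\times D}$, with opposite arcs receiving transposed matrices. It has \emph{variance bounds} $(\Sigma_0,\Sigma_1)$ if
\[
\pE|\xi_u|^2\le\Sigma_0\ \text{ for all }u,
\qquad
\sum_{f=u\to v}w_f\,\pE|B_f\xi_v|^2\le\Sigma_1 .
\]
It is \emph{$Q$-bounded} if $D$, $|\xi_u(x)|$ and $\|B_f\|$ are always at most $Q$, and $\Sigma_0,\Sigma_1\in[1/Q,Q]$. The \emph{correlation} of an edge $e$ with arc $f=u\to v$ is $\mathrm{cor}(e)=\pE\ip{\xi_u}{B_f\xi_v}$.
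\end{definition}

If the total weight is at most $1$, Cauchy--Schwarz gives $\sum_e w_e\,\mathrm{cor}(e)\le\sqrt{\Sigma_0\Sigma_1}$. Our key technical theorem improves this by nearly a factor $\sqrt r$ on sparse graphs. We prove it in Section~\ref{sec:tech}.

\begin{theorem}\label{thm:cs}
Let $Q\ge2$ and $1/Q\le r\le1$, and let $K\ge n^\alpha(Q\log 2n)^{40}$ be an integer. Let $G$ be an $n$-vertex graph that is dominated by $\pi$ and is $(n^{-b},r)$-sparse. Let $\mu$ be $2K$-local with $\GC_\pi(\mu)\le1/K$. Then every $Q$-bounded system satisfies
\[
\sum_e w_e\,\mathrm{cor}(e)\ \le\ 4\,r^{\beta/2}\sqrt{\Sigma_0\Sigma_1}.
\]
\end{theorem}

On a general graph, we first remove dense small sets.

\begin{corollary}\label{cor:dich}
Let $Q,r,K$ be as above. Let $G$ be an $n$-vertex graph of total weight $1$, with standard measure $\pi$. Let $\mu$ be $2K$-local with $\GC_\pi(\mu)\le1/K$, and fix a $Q$-bounded system. Then at least one of the following holds.
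\begin{enumerate}
\item[(i)] There are disjoint sets $S_i$, each of size at most $2n^{1-b}$, with $\sum_i w(S_i)\ge r/4$.
\item[(ii)] There is an edge set $F$ of weight at least $1/2$ with $\sum_{e\in F}w_e\,\mathrm{cor}(e)\le 8r^{\beta/2}\sqrt{\Sigma_0\Sigma_1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
While the remaining vertices contain a set $S$ with $\pi(S)\le n^{-b}$ and $w(S)>2r\pi(S)$, remove that set. Each removed set has size at most $2n^{1-b}$, since $\pi\ge\frac1{2n}$. Let $U$ be their union. If $\pi(U)\ge1/8$, then (i) holds.

Otherwise, the edges touching $U$ have weight at most $2\sum_{u\in U}\deg(u)\le4\pi(U)<1/2$. Let $F$ consist of the other edges. After its weights are halved, $F$ is dominated by $\pi$ and is $(n^{-b},r)$-sparse. The variance bounds remain valid, so Theorem~\ref{thm:cs} gives (ii).
\end{proof}

From now on, let
\[
L=\lceil n^\alpha(q\log 2n)^{C}\rceil,
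\]
where $C$ is a sufficiently large absolute constant. The next proposition applies Corollary~\ref{cor:dich} to the constraint matrices themselves. Note that every $2$-CSP is a $q$-to-$q$ game.

\begin{proposition}\label{prop:step}
Consider a $d$-to-$d$ game with $d\le q$. Let $R\ge3L$, $c=\SA_R$ and $q^{-40}\le r\le1$. Then at least one of the following holds.
\begin{enumerate}
\item[(a)] There are an $(R-L)$-local $\mu$ and disjoint sets $S_i$, each of size at most $2n^{1-b}$, such that the constraints inside the sets contribute at least $cr/8$ to the value of $\mu$.
\item[(b)] $\OPT\ge c^2/128$.
\item[(c)] $\OPT\ge 2^{-17}c^3/(qr^\beta)$, and $d>2^{-14}c^2/r^{\beta}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Recall that $c\ge q^{-2}$. Let $\pi_0$ be the standard measure of the constraint graph with weights $\omega_e$. Apply Lemma~\ref{lem:pin} to an optimal solution. This gives an $(R-L)$-local $\mu$ whose value $c'$ and global correlation satisfy
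\begin{equation}\label{eq:pinned}
c'\ge c/2,\qquad \GC_{\pi_0}(\mu)\le 4q^2(\ln q)/L .
\end{equation}

\emph{The graph.} Put $c_e=\mu_{uv}(P_e)$. Let $G$ be the constraint graph with weights $w_e=\omega_ec_e/c'$, and let $\pi$ be its standard measure. Since $w_e\le2q^2\omega_e$, we have $\pi\le2q^2\pi_0$. Hence $\GC_\pi(\mu)\le16q^6(\ln q)/L$. Take $Q=q^{40}$ and $K=\lceil n^\alpha(Q\log 2n)^{40}\rceil$. For large $C$, the pseudodistribution $\mu$ is $2K$-local and $\GC_\pi(\mu)\le1/K$.

\emph{Independent rounding.} Define the smoothed marginals
\begin{equation}\label{eq:smooth}
\sigma_u(x)=\tfrac12\mu_u(x)+\tfrac1{2q}.
\end{equation}
Let $\rho_e$ be the probability that $e$ is satisfied when each label is drawn independently from $\sigma_u$. Put $\rho=\sum_e\omega_e\rho_e$. Then $1/(4q^2)\le\rho\le\OPT$ and $\sum_ew_e\rho_e\le\rho/c'$.

\emph{The system.} Let $\xi_u=\mathbf e_{X_u}-\mu_u\in\R^q$, where $\mathbf e_x$ is a standard basis vector. For an arc $f=u\to v$ of $e$, let $B_f$ be the $0/1$ matrix of $P_e$, with rows indexed by the label of $u$. We have $\pE|\xi_u|^2\le1$. Using $\mu_u\le2\sigma_u$ and $1\le2q\sigma_u$, we get
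\begin{align*}
\mathrm{cor}(e)&=c_e-\mu_u^\top B_f\mu_v\ \ge\ c_e-4\rho_e,\\
\pE|B_f\xi_v|^2&\le\pE|B_f\mathbf e_{X_v}|^2=\mathbf 1^\top B_f\mu_v\ \le\ \min\{d,\ 4q\rho_e\}.
\end{align*}
So we may take $\Sigma_0=1$ and $\Sigma_1=\min\{d,4q\rho/c'\}\in[1/q,q]$. The system is $Q$-bounded.

Now apply Corollary~\ref{cor:dich}. Case (i) gives (a). In case (ii), Cauchy--Schwarz gives
\[
\sum_{e\in F}w_ec_e=\frac1{c'}\sum_{e\in F}\omega_ec_e^2\ \ge\ \frac1{c'}\Big(\sum_{e\in F}\omega_ec_e\Big)^2\ \ge\ \frac{c'}4 .
\]
Therefore
\[
\frac{c'}4-\frac{4\rho}{c'}\ \le\ 8\sqrt{r^\beta\Sigma_1}.
\]
If $\rho\ge c'^2/32$, then (b) holds. Otherwise the left side exceeds $c'/8\ge c/16$, so $r^\beta\Sigma_1>2^{-14}c^2$. Since $\Sigma_1\le\min\{d,8q\,\OPT/c\}$, this gives (c).
\end{proof}

\begin{theorem}\label{thm:main}
Let $1/2<\alpha<1$ and $R\ge3L$. Every $2$-CSP satisfies
\[
\OPT\ \ge\ 2^{-17}\,(\SA_R)^3\,q^{-\alpha/(3\alpha-1)} .
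\]
\end{theorem}

\begin{proof}
Take $b=1-\alpha$, so that $\beta=2-1/\alpha$. Apply Proposition~\ref{prop:step} with $d=q$ and
\[
r=q^{-1/(1+\beta)}=q^{-\alpha/(3\alpha-1)}.
\]
In case (a), each $S_i$ has size at most $2n^\alpha\le R-L$. Sampling its labels from $\mu_{S_i}$ shows that $\OPT\ge cr/8$. Case (b) is immediate. In case (c), use $qr^\beta=1/r$.
\end{proof}

For $\alpha=1-\delta$ with $\delta\le1/4$, the exponent $\alpha/(3\alpha-1)$ is at most $\frac12+\delta$. Taking $\delta=1/(4\log q)$ gives the bound in Theorem~\ref{thm:intro}. The proof is algorithmic. The conditioning and the sets $S_i$ can be found by exhaustive search in time $(nq)^{O(R)}$, and the remaining steps only sample from local distributions.

\subsection{$d$-to-$d$ games}

\begin{corollary}\label{cor:dtod}
Let $0<\epsilon\le1$, $\delta=1/(4\log(2d/\epsilon))$, $\alpha=1-\delta$ and $R\ge3L$. If a $d$-to-$d$ game with $d\le q$ has $\SA_R=c\ge\epsilon$, then $\OPT\ge\Omega(c^3/d)$.
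\end{corollary}

\begin{proof}
Take $b=\delta$, so that $1/\beta\le1+2\delta\le3/2$. Let $r=(2^{-14}c^2/d)^{1/\beta}$. Then $r\ge q^{-40}$ because $c\ge q^{-2}$. Also $r=\Omega(c^2/d)$, because $(c^2/d)^{2\delta}\ge1/2$. This choice of $r$ rules out case (c) of Proposition~\ref{prop:step}. Cases (a) and (b) give the claim as before.
\end{proof}

\subsection{An improved Cauchy--Schwarz inequality on sparse graphs}\label{sec:tech}

We now prove Theorem~\ref{thm:cs}. If $r>1/16$, then $4r^{\beta/2}\ge1$ and ordinary Cauchy--Schwarz suffices. So assume that $\lambda:=2\sqrt r\le1/2$, and put $\nu=n^{-b}$.

\paragraph{A change of basis.}
Let $\tau=\Sigma_1/\Sigma_0$. For each vertex $v$ and each arc $f=u\to v$, define
\[
N_v=\tau I+\frac1{\pi(v)}\sum_{f\text{ into }v}w_fB_f^\top B_f,
\qquad
W_f=\sqrt\tau\,N_u^{-1/2}B_fN_v^{-1/2},
\qquad
\zeta_v=\frac{N_v^{1/2}\xi_v}{\sqrt{2\Sigma_1}} .
\]
Opposite arcs again carry transposed matrices. Since $\tau N_u^{-1}\preceq I$, every vertex $v$ satisfies
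\begin{equation}\label{eq:contract}
\sum_{f\text{ into }v}w_fW_f^\top W_f\ \preceq\ \pi(v)\,N_v^{-1/2}(N_v-\tau I)N_v^{-1/2}\ \preceq\ \pi(v)I .
\end{equation}
The variance bounds and the estimate $\|N_v\|\le2Q^2$ give
\begin{equation}\label{eq:zeta}
\sum_v\pi(v)\,\pE|\zeta_v|^2\le\frac{\tau\Sigma_0+\Sigma_1}{2\Sigma_1}=1,
\qquad |\zeta_v|^2\le Q^5 .
\end{equation}

For functions $\psi\colon V\to\R^D$, we use the norms $\|\psi\|_1=\E_{u\sim\pi}|\psi(u)|$ and $\|\psi\|_2^2=\E_{u\sim\pi}|\psi(u)|^2$. We write $\ip{\cdot}{\cdot}_\pi$ for the corresponding inner product. Define the self-adjoint operator $A$ and its moments by
\[
(A\psi)(u)=\frac1{\pi(u)}\sum_{f=u\to v}w_fW_f\psi(v),
\qquad
m_s=\pE\ip{\zeta}{A^s\zeta}_\pi .
\]
Then
\[
\theta:=m_1=\frac{\sum_ew_e\,\mathrm{cor}(e)}{2\sqrt{\Sigma_0\Sigma_1}},
\]
so it suffices to prove $\theta\le\lambda^\beta$. We know that $\theta\le1$, and we may assume that $\theta\ge0$. We will bound a high moment $m_t$ from below and from above.

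\paragraph{The lower bound.}
This is the spider argument of~\cite{OS19}, with vectors carried along the legs.

\begin{lemma}\label{lem:spider}
For every even $t\ge2$, we have $m_t\ge\theta^t-t^2/(K-1)$.
\end{lemma}

\begin{proof}
A \emph{leg} of length $s$ from $u_0$ is a random walk $u_0,\dots,u_s$. From a vertex $u$, it takes each outgoing arc $f$ with probability $w_f/\pi(u)$, and it dies with the remaining probability. If its arcs are $f_1,\dots,f_s$, its \emph{vote} is $W_{f_1}\cdots W_{f_s}\zeta_{u_s}$. A leg that dies votes $0$. Averaged over the walk, the vote equals $(A^s\zeta)(u_0)$.

For $u_0\sim\pi$ and $s\ge1$, the mean squared length of the vote is
\[
\sum_{f_1,\dots,f_s}w_{f_1}\prod_{k=2}^s\frac{w_{f_k}}{\pi(u_{k-1})}\ \pE\,|W_{f_1}\cdots W_{f_s}\zeta_{u_s}|^2 .
\]
Summing over $f_1$ with~\eqref{eq:contract} bounds this by the same quantity for length $s-1$. By induction and~\eqref{eq:zeta}, it is at most $1$.

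Fix lengths $i,j\ge0$ and a number $y\in[0,1]$. From a root $u_0\sim\pi$, grow $K$ legs of length $j$ and $K$ legs of length $i$, all independently. Let $Z_k$ be the $k$th vote of the first kind minus $y$ times the $k$th vote of the second kind. There are at most $2K$ endpoints, so we can sample their labels from $\mu$. The $Z_k$ are then true random variables, and $\E|Z_k|^2\le4$. For $k\ne k'$,
\[
\E\ip{Z_k}{Z_{k'}}=\pE\,\|(A^j-yA^i)\zeta\|_2^2=m_{2j}-2y\,m_{i+j}+y^2m_{2i}.
\]
Expanding $\E|\sum_kZ_k|^2\ge0$ gives
\begin{equation}\label{eq:psd}
m_{2j}-2y\,m_{i+j}+y^2m_{2i}\ \ge\ -\eta,\qquad\text{where }\eta=\frac4{K-1}.
\end{equation}

Take $(i,j,y)=(0,1,\theta)$. Since $m_0\le1$, we get $m_2\ge\theta^2-\eta$. Put $\Delta_s=m_{2s+2}-\theta^2m_{2s}$, so that $\Delta_0\ge-\eta$. Taking $(i,j,y)=(s-1,s+1,\theta^2)$ in~\eqref{eq:psd} gives $\Delta_s\ge\theta^2\Delta_{s-1}-\eta$. Hence $\Delta_s\ge-(s+1)\eta$. For $t=2\ell$ we conclude that
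\[
m_{2\ell}=\theta^{2\ell-2}m_2+\sum_{s=1}^{\ell-1}\theta^{2(\ell-1-s)}\Delta_s\ \ge\ \theta^{2\ell}-\ell^2\eta. \qedhere
\]
\end{proof}

\paragraph{The upper bound.}
Sparsity makes $A$ contract any function that is not already spread out. The orientation step below is a matrix version of a bound of Hayes~\cite{Hay06}.

\begin{lemma}\label{lem:smooth}
If $\|\psi\|_1\le1$, then $\|A\psi\|_1\le1$ and $\|A\psi\|_2\le\lambda\|\psi\|_2+3/\sqrt\nu$.
\end{lemma}

\begin{proof}
By Cauchy--Schwarz and~\eqref{eq:contract}, $\sum_{f\text{ into }v}w_f|W_f\psi(v)|\le\pi(v)|\psi(v)|$. Summing over $v$ proves the first claim.

Next, suppose $T$ is defined like $A$, but uses only a subset of the arcs. Suppose the chosen arcs leaving each $u$ have weight at most $h\,\pi(u)$. Then for every $\phi$,
\begin{equation}\label{eq:T}
\|T\phi\|_2^2\ \le\ h\sum_{f=u\to v}w_f|W_f\phi(v)|^2\ \le\ h\,\|\phi\|_2^2,
\end{equation}
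again by Cauchy--Schwarz and~\eqref{eq:contract}. In particular, $\|A\|\le1$.

Let $\pi(S)\le\nu$. By sparsity, every nonempty $S'\subseteq S$ contains a vertex $u$ whose degree within $S'$ is at most $r\pi(u)$. Removing such vertices one at a time orders $S$, so that the arcs from each $u$ to later vertices weigh at most $r\pi(u)$. Let $T$ use these forward arcs. Then $\mathbf 1_SA\mathbf 1_S=T+T^*$, and~\eqref{eq:T} gives $\|\mathbf 1_SA\mathbf 1_S\|\le2\sqrt r=\lambda$.

Finally, let $S$ be the set of vertices where $|\psi|$ or $|A\psi|$ exceeds $2/\nu$. Markov's inequality gives $\pi(S)\le\nu$. Both $\mathbf 1_{S^c}\psi$ and $\mathbf 1_{S^c}A\psi$ have $2$-norm at most $\sqrt{2/\nu}$. The second claim now follows from
\[
A\psi=\mathbf 1_SA\mathbf 1_S\psi+\mathbf 1_SA\mathbf 1_{S^c}\psi+\mathbf 1_{S^c}A\psi. \qedhere
\]
\end{proof}

\begin{lemma}\label{lem:upper}
For every $t\ge1$, we have $m_t\le Q^6K^{-1/2}\big(\lambda^t\sqrt n+3t/\sqrt\nu\big)$.
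\end{lemma}

\begin{proof}
For $v\in V$ and $j\le D$, let $\psi_{v,j}$ equal $\mathbf e_j/\pi(v)$ at $v$ and $0$ elsewhere. Its $1$-norm is $1$ and its $2$-norm is $\pi(v)^{-1/2}$. Iterating Lemma~\ref{lem:smooth} gives $\|A^t\psi_{v,j}\|_2\le\lambda^t\pi(v)^{-1/2}+3t/\sqrt\nu$. By the triangle inequality,
\begin{equation}\label{eq:HS}
\Big(\E_{v\sim\pi}\sum_j\|A^t\psi_{v,j}\|_2^2\Big)^{1/2}\le\sqrt D\,\big(\lambda^t\sqrt n+3t/\sqrt\nu\big).
\end{equation}

Let $C_{uv}=\pE\,\zeta_u\zeta_v^\top$. The vectors are centered, so~\eqref{eq:zeta} bounds the Frobenius norm by $\|C_{uv}\|_F\le Q^5\|\mu_{uv}-\mu_u\otimes\mu_v\|_1$. Thus $\E_{u,v\sim\pi}\|C_{uv}\|_F^2\le Q^{10}/K$. Expanding $\zeta$ in the functions $\psi_{v,j}$ gives
\[
m_t=\E_{u,v\sim\pi}\sum_j\ip{(A^t\psi_{v,j})(u)}{C_{uv}\mathbf e_j}.
\]
The lemma follows from Cauchy--Schwarz, \eqref{eq:HS} and $D\le Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cs}]
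Let $t$ be the least positive even integer with $\lambda^t\le n^{-(1-b)/2}$. Then $t\le2\log 2n$ and $\lambda^t\ge\lambda^2n^{-(1-b)/2}$. Lemmas~\ref{lem:spider} and~\ref{lem:upper}, together with the lower bound on $K$, give
\[
\theta^t\ \le\ \frac{4tQ^6n^{b/2}}{\sqrt K}+\frac{t^2}{K-1}\ \le\ \frac{n^{-(\alpha-b)/2}}Q\ \le\ \big(\lambda^2n^{-(1-b)/2}\big)^\beta\ \le\ \lambda^{\beta t}.
\]
The third inequality uses $\lambda^{2\beta}\ge\lambda^2\ge1/Q$. Hence $\theta\le\lambda^\beta\le2r^{\beta/2}$, as required.
\end{proof}

\section{Lower bounds}\label{sec:lb}

In this section we show that the factor $1/\sqrt q$ in Theorem~\ref{thm:intro} and the factor $1/d$ in Corollary~\ref{cor:dtod} are optimal.

\begin{theorem}\label{thm:lb}
Let $p\ge3$ be prime. For infinitely many $n$, there is an $n$-variable $p$-to-$p$ game over an alphabet of size $p^2$ that has $\OPT\le38/p$ and degree-$\Omega_p(n)$ SOS value $1$.
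\end{theorem}

Theorem~\ref{thm:introlb} is trivial for $q<9$. For larger $q$, take the largest prime $p\le\sqrt q$ and pad the alphabet with labels that satisfy no constraint.

\paragraph{The instance.}
Take $N$ \emph{points} and $n=p^4N$ \emph{lines}. Each line $\ell$ independently chooses a uniformly random tuple of distinct points $(v_{\ell,z})_{z\in\F_p}$. It also chooses independent uniform shifts $a_{\ell,z}\in\F_p$. We call $(\ell,z)$ an \emph{incidence} at the point $v_{\ell,z}$.

The variables of the game are the lines, and a label is a pair $(s,t)\in\F_p^2$. Under this label, the incidence $(\ell,z)$ casts the vote $s+tz-a_{\ell,z}$. To sample a constraint, pick a uniform incidence and then an independent uniform incidence at the same point. The constraint requires their votes to agree.

We discard the constraints in which the two incidences coincide, and renormalize. These constraints always hold, so discarding them cannot raise the value of any labeling. Each remaining constraint joins two distinct lines and is $p$-to-$p$.

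For the SOS value we use the following known result.

\begin{theorem}[\cite{Tul09,KMOW17}]\label{thm:kmow}
Fix a prime $p$, an integer $\Delta$, and a linear code $\mathcal C\subseteq\F_p^k$ in which any two coordinates of a random codeword are independent and uniform. Choose $\Delta N$ constraints $x_S+a\in\mathcal C$ on $x\in\F_p^N$ independently, where $S$ is a uniform tuple of $k$ distinct indices and $a\in\F_p^k$ is uniform. For large $N$, with probability at least $.99$, there is an SOS pseudoexpectation of degree $\Omega_{p,k,\Delta}(N)$ that satisfies all the constraints.
\end{theorem}

For the true value we need to know how well a random line can match a fixed table of scores. Given $g_1,\dots,g_N\in[0,1]^{\F_p}$, define
\[
\|g\|^2=\frac1N\sum_i|g_i|^2,
\qquad
\Phi_\ell(g)=\max_{s,t}\ \frac1p\sum_{z\in\F_p}g_{v_{\ell,z}}(s+tz-a_{\ell,z}).
\]

\begin{lemma}\label{lem:line}
For every fixed $g$, we have $\E\,\Phi_\ell(g)\le4\|g\|/\sqrt p$.
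\end{lemma}

\begin{proof}
Condition on the points of $\ell$, and let $M^2=\sum_z|g_{v_{\ell,z}}|^2$. We may assume $M>0$. For fixed $(s,t)$, the variables $Y_z=g_{v_{\ell,z}}(s+tz-a_{\ell,z})/M$ are independent and lie in $[0,1]$. They satisfy $\sum_z\E Y_z^2=1/p$, and therefore $\sum_z\E Y_z\le1$.

For $y\in[0,1]$ we have $p^y\le1+y\ln p+py^2$. Hence $\E\,p^{\sum_zY_z}\le\exp(\ln p+1)\le p^2$. Summing over the $p^2$ labels and applying Jensen's inequality gives $\E\max_{s,t}\sum_zY_z\le4$. So $\E\,\Phi_\ell(g)\le4\,\E[M]/p$. Finally, $\E[M]^2\le\E[M^2]=p\|g\|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lb}]
Let $d_i$ be the number of incidences at the point $i$. It is binomial with mean $p^5$. Call $i$ \emph{thin} if $d_i<p^5/2$. Consider the following three events.
\begin{enumerate}
\item The conclusion of Theorem~\ref{thm:kmow} holds for the code $\{(s+tz)_{z\in\F_p}:s,t\in\F_p\}$, with one constraint per line. This has probability at least $.99$.
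\item Thin points carry at most a $1/p$ fraction of the incidences. By Chebyshev's inequality, a point is thin with probability at most $4/p^5$. By Markov's inequality, this event has probability at least $1/2$.
\item Every $g$ with entries in $\{0,\frac1p,\dots,1\}$ satisfies $\frac1n\sum_\ell\Phi_\ell(g)\le4\|g\|/\sqrt p+1/p$. By Lemma~\ref{lem:line} and Hoeffding's inequality, this fails with probability at most $(p+1)^{pN}e^{-2n/p^2}=o(1)$.
\end{enumerate}
For large $N$, fix an instance for which all three events hold.

\emph{SOS value.} Let the line $\ell$ take the label $(s,t)$ defined by $s=x_{v_{\ell,0}}+a_{\ell,0}$ and $s+t=x_{v_{\ell,1}}+a_{\ell,1}$. The indicator of each label is a product of two indicators of $x$. Substitution therefore gives a pseudoexpectation for the game, with half the degree. The constraint of $\ell$ says that each incidence $(\ell,z)$ votes for $x_{v_{\ell,z}}$. Each constraint of the game thus follows from two line constraints, which involve at most $2p$ variables. So the SOS value is $1$.

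\emph{True value.} Fix a labeling, and let $h_i$ be the distribution of the votes at the point $i$. Before any constraints are discarded, the labeling has value
\[
\mathrm{val}=\sum_i\frac{d_i}{pn}\,|h_i|^2 .
\]
Set $g_i=0$ if $i$ is thin. Otherwise, let $g_i$ be $h_i$ with its entries rounded down to multiples of $1/p$. Points that are not thin have $d_i/(pn)\ge1/(2N)$, so $\|g\|^2\le2\,\mathrm{val}$. The second and third events give
\[
\mathrm{val}\ \le\ \frac2p+\sum_i\frac{d_i}{pn}\ip{g_i}{h_i}
\ \le\ \frac2p+\frac1n\sum_\ell\Phi_\ell(g)
\ \le\ \frac3p+4\sqrt{\frac{2\,\mathrm{val}}p}
\ \le\ \frac{19}p+\frac{\mathrm{val}}2 .
\]
Hence $\mathrm{val}\le38/p$.
\end{proof}

\section{Guarantees for any value and any exponent}\label{sec:more}

\subsection{Instances of small value}

When the value is small, different labels of one variable may belong in different clusters. We therefore cluster variable--label pairs.

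\begin{theorem}\label{thm:ratio}
Let $1/2<\alpha<1$ and $R\ge3L$. Every $2$-CSP satisfies
\[
\OPT\ \ge\ \tfrac1{800}\,q^{-2\alpha/(4\alpha-1)}\,\SA_R .
\]
\end{theorem}

For $\alpha=1-\delta$ with $\delta\le1/4$, the exponent is at most $\frac23+\delta$. This gives the first part of Theorem~\ref{thm:introratio}.

\begin{proof}
Take $b=1-\alpha$ and $r=q^{-2/(2+\beta)}=q^{-2\alpha/(4\alpha-1)}$. Note that $r^{\beta/2}=1/(qr)$. Let $c=\SA_R$, and define $\mu$, $c'$, $\pi_0$ and $\sigma_u$ as in~\eqref{eq:pinned} and~\eqref{eq:smooth}.

For a constraint $e$ on $u,v$ and a pair $(x,y)\in P_e$, give the triple $(e,x,y)$ the mass $\omega_e\mu_{uv}(x,y)$. The total mass is $c'$. Put $H=200/r$, and call the triple \emph{heavy} if $\mu_{uv}(x,y)>H\sigma_u(x)\sigma_v(y)$. If heavy triples carry at most half the mass, independent rounding gives $\OPT\ge c'/(2H)\ge cr/800$. So assume they carry more than half.

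Form a graph on $V\times[q]$, with an edge from $(u,x)$ to $(v,y)$ for each heavy triple. Weight the edges by mass, normalized to total $1$. Attach a copy of the variable $X_u$ to each vertex $(u,x)$. The standard measure $\pi$ of this graph satisfies $\sum_x\pi(u,x)\le4q^2\pi_0(u)$, so $\GC_\pi(\mu)\le64q^6(\ln q)/L$. For large $C$, Corollary~\ref{cor:dich} therefore applies, with $nq$ vertices and $Q=q^{40}$.

Use the scalar system
\[
\xi_{u,x}=\frac{\mathbf 1[X_u=x]-\mu_u(x)}{\sqrt{\sigma_u(x)}},\qquad B_f=1,\qquad \Sigma_0=\Sigma_1=2 .
\]
Every edge has correlation at least $(H-4)\sqrt{\sigma_u(x)\sigma_v(y)}\ge H/(4q)$. Case (ii) would give $H/(8q)\le16/(qr)$, which is false. So case (i) holds. We obtain disjoint sets $S_i\subseteq V\times[q]$, each of size at most $2(nq)^\alpha\le R-L$, whose internal edges have total mass at least $rc'/8$.

Independently for each $i$, sample an assignment $X^{(i)}$ from $\mu$ to the variables that appear in $S_i$. We say that $S_i$ \emph{proposes} $x$ to $u$ if $(u,x)\in S_i$ and $X^{(i)}_u=x$. Each variable independently accepts one of its proposals uniformly at random. A variable with no proposals takes an arbitrary label. Each set makes at most one proposal to $u$. Since the sets are disjoint, the expected number of proposals to $u$ is at most $\sum_x\mu_u(x)=1$.

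Consider a heavy triple $(e,x,y)$ whose edge lies inside $S_i$. With probability $\mu_{uv}(x,y)$, the set $S_i$ proposes both $x$ to $u$ and $y$ to $v$. Let $M_u$ and $M_v$ count the proposals that $u$ and $v$ receive from other sets. These counts are independent of $X^{(i)}$. The function $(s,t)\mapsto1/(st)$ is convex for $s,t>0$, so both proposals are accepted with probability
\[
\E\,\frac1{(1+M_u)(1+M_v)}\ \ge\ \frac14 .
\]
Summing over the triples gives $\OPT\ge rc'/32\ge rc/64$.
\end{proof}

\begin{remark}
Theorems~\ref{thm:main} and~\ref{thm:ratio} extend to constraints on $k$ distinct variables, at the cost of a factor $O(k^2q^{k-2})$. Project each constraint onto its first two variables, which cannot lower the LP value, and round the resulting $2$-CSP. Then keep each label with probability $1/k$, and otherwise resample it uniformly. A constraint whose projection was satisfied is now satisfied with probability at least $k^{-2}((1-1/k)/q)^{k-2}$.
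\end{remark}

\subsection{Fewer rounds}

When $\alpha\le1/2$, the sets in Proposition~\ref{prop:step} are too large to sample directly, so we round them recursively.

\begin{theorem}\label{thm:alla}
For every $0<\alpha<1$ there are $\gamma=\gamma(\alpha)>0$ and $R=O_\alpha(L)$ such that every $2$-CSP satisfies $\OPT\ge\Omega_\alpha\big((\SA_R)^3q^{-1+\gamma}\big)$.
\end{theorem}

\begin{proof}
Take $b=\alpha/2$ and $J=\lceil\frac2\alpha\ln\frac1\alpha\rceil$. For $0\le j\le J$, put
\[
n_j=2^{2/\alpha}\,n^{(1-b)^{J-j}},\qquad R_j=\lceil n_0\rceil+(j+2)L,\qquad\gamma_j=(\beta/4)^j .
\]
Then $n_J\ge n$, $n_0\le2^{2/\alpha}n^\alpha$ and $2n_j^{1-b}=n_{j-1}$. We show by induction that every instance with at most $\min\{n,n_j\}$ variables satisfies
\[
\OPT\ \ge\ \kappa_j\,(\SA_{R_j})^3,\qquad\text{where }\kappa_j=2^{-17j}q^{-1+\gamma_j}.
\]
For $j=0$ the relaxation is exact. For $j\ge1$, apply Proposition~\ref{prop:step} with $d=q$, $R=R_j$ and $r=q^{-\gamma_{j-1}/4}$. Cases (b) and (c) give the claim directly.

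In case (a), consider the sets $S_i$ whose internal constraints have total weight $\omega(S_i)>0$. Let $c_i$ be the $R_{j-1}$-round value of the normalized instance induced on $S_i$. Then $\sum_i\omega(S_i)c_i\ge cr/8$ and $\sum_i\omega(S_i)\le1$. The induction hypothesis and Jensen's inequality give
\[
\OPT\ \ge\ \kappa_{j-1}\sum_i\omega(S_i)\,c_i^3\ \ge\ \kappa_{j-1}(cr/8)^3\ \ge\ \kappa_jc^3 .
\]
The theorem is the case $j=J$.
\end{proof}

\begin{thebibliography}{KMOW17}

\bibitem[ABS15]{ABS15} S.~Arora, B.~Barak, and D.~Steurer. Subexponential algorithms for Unique Games and related problems. \emph{J.~ACM}, 2015.

\bibitem[BCG$^+$12]{BCG12} A.~Bhaskara, M.~Charikar, V.~Guruswami, A.~Vijayaraghavan, and Y.~Zhou. Polynomial integrality gaps for strong SDP relaxations of Densest $k$-Subgraph. In \emph{SODA}, 2012.

\bibitem[BRS11]{BRS11} B.~Barak, P.~Raghavendra, and D.~Steurer. Rounding semidefinite programming hierarchies via global correlation. In \emph{FOCS}, 2011.

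\bibitem[Cha16]{Cha16} S.~O.~Chan. Approximation resistance from pairwise-independent subgroups. \emph{J.~ACM}, 2016.

\bibitem[CMM09]{CMM09} M.~Charikar, K.~Makarychev, and Y.~Makarychev. Integrality gaps for Sherali--Adams relaxations. In \emph{STOC}, 2009.

\bibitem[DS14]{DS14} I.~Dinur and D.~Steurer. Analytical approach to parallel repetition. In \emph{STOC}, 2014.

\bibitem[Hay06]{Hay06} T.~P.~Hayes. A simple condition implying rapid mixing of single-site dynamics on spin systems. In \emph{FOCS}, 2006.

\bibitem[HST20]{HST20} S.~B.~Hopkins, T.~Schramm, and L.~Trevisan. Subexponential LPs approximate Max-Cut. In \emph{FOCS}, 2020. arXiv:1911.10304.

\bibitem[KKN26]{KKN26} T.~Koana, S.~Kumabe, and J.~Nederlof. Subexponential-time algorithms for $k$-Set Cover and Hamiltonicity via containers. arXiv:2612.05927, 2026.

\bibitem[KKT16]{KKT16} G.~Kindler, A.~Kolla, and L.~Trevisan. Approximation of non-boolean 2CSP. In \emph{SODA}, 2016.

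\bibitem[KL26]{KL26} P.~K.~Kothari and A.~D.~Lin. An approximate Cauchy--Schwarz inequality and improved bounds for Sherali--Adams refutation of semirandom CSPs. arXiv:2608.18048, 2026.

\bibitem[KMOW17]{KMOW17} P.~K.~Kothari, R.~Mori, R.~O'Donnell, and D.~Witmer. Sum of squares lower bounds for refuting any CSP. In \emph{STOC}, 2017. arXiv:1701.04521.

\bibitem[KS66]{KS66} H.~Kesten and B.~P.~Stigum. Additional limit theorems for indecomposable multidimensional Galton--Watson processes. \emph{Ann.\ Math.\ Statist.}, 1966.

\bibitem[MZ24]{MZ24} D.~Minzer and K.~Z.~Zheng. Near optimal alphabet-soundness tradeoff PCPs. In \emph{STOC}, 2024. arXiv:2404.07441.

\bibitem[OS19]{OS19} R.~O'Donnell and T.~Schramm. Sherali--Adams strikes back. In \emph{CCC}, 2019. arXiv:1812.09967.

\bibitem[RT12]{RT12} P.~Raghavendra and N.~Tan. Approximating CSPs with global cardinality constraints using SDP hierarchies. In \emph{SODA}, 2012.

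\bibitem[Ste10]{Ste10} D.~Steurer. Subexponential algorithms for $d$-to-$1$ two-prover games and for certifying almost perfect expansion. Manuscript, 2010.

\bibitem[Tul09]{Tul09} M.~Tulsiani. CSP gaps and reductions in the Lasserre hierarchy. In \emph{STOC}, 2009.

\end{thebibliography}
\end{document}
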